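# PSEUDOEFFECTIVE CLASSES WITH ZERO PUSH-FORWARD AND THE DEBARRE–JIANG–VOISIN CONJECTURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Debarre, Jiang and Voisin conjectured that a pseudoeffective class killed by a morphism of projective manifolds is a limit of effective cycles which the morphism contracts.

We use duality to restate the conjecture as a lower bound for integrals over subvarieties, and we show that this bound can fail. The conjecture is false for $p$-cycles for every $p\ge3$. When $p\geq4$ it is false even for integral classes.

## §1. Introduction.

This paper concerns the following question. *If a morphism kills a limit of classes of positive holomorphic chains, can the chains be chosen so that it kills each of them?* We first state the results. A dual form of the question is derived in Section 2, and the remaining sections answer it.

Let $\pi:X\to Y$ be a morphism of complex projective manifolds. Denote by $\mathcal E_p(X)\subset H_{2p}(X;\mathbf R)$ the closed convex cone generated by the irreducible $p$-dimensional subvarieties. Its elements are the **pseudoeffective** classes. A subvariety $Z$ is **contracted** if $\dim\pi(Z)<\dim Z$. The contracted $p$-dimensional subvarieties generate a closed convex subcone $\mathcal E_p(\pi)$. The Strong Conjecture of Debarre, Jiang and Voisin [DJV] is the equality
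$$\mathcal E_p(X)\cap\ker\pi_*\ =\ \mathcal E_p(\pi).\tag{1.1}$$

**THEOREM 1.1.** *There is an abelian scheme $Y\to C$ of relative dimension three over a smooth projective curve with the following property. Let $X=Y\times_CY\times_CY$, and let $\pi:X\to Y$ be the first projection. Then some $\alpha\in\mathcal E_3(X)$ satisfies $\pi_*\alpha=0$ and $\alpha\notin\mathcal E_3(\pi)$.*

**THEOREM 1.2.** *For every $p\ge4$ and $n\ge p+6$ there are a smooth morphism $\pi':X'\to Y'$ of projective manifolds, with $\dim X'=n$, and an integral algebraic class $\beta\in\mathcal E_p(X')$ such that $\pi'_*\beta=0$ and $\beta\notin\mathcal E_p(\pi')$.*

**Note 1.3.** In both theorems the class is separated from the contracted cycles by a polynomial in real divisor classes. Hence the conjecture also fails with numerical equivalence in place of homology, which is the form studied in [FL₁].

**Remark 1.4.** Equality (1.1) is proved for curves and for divisors in [DJV], where this circle of conjectures is also related to the generalized Hodge conjecture. Fulger and Lehmann [FL₁] proved further cases, including morphisms of relative dimension one from fourfolds. We know of no earlier counterexample. The Weak Conjecture asks only that the left side of (1.1) lie in the linear span of the right side (see also [FL₂]). We make no claim about it.

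**Remark 1.5.** Theorem 2.2 resembles a result of Harvey and Lawson [HL]. They use the Bipolar Theorem to turn the existence of a positive current with given boundary into a lower bound on linking numbers. They then show that, for such boundaries, holomorphic chains can replace currents. The first step has an analogue for $\mathcal E_p(\pi)$, but the second fails for closed cycles. Subvarieties carry rational Hodge structures, and this gives an inequality which contracted chains satisfy and currents violate (Remark 6.1). That closed cycles obey more inequalities than currents was seen on abelian varieties in [DELV].

**Remark 1.6.** Several ingredients come from elsewhere. Complete families of genus three curves are obtained from Shimura varieties in [F]. Betti forms, and their rescaling by multiplication maps, are used as in [CGHX]. The computation in Section 5 uses the calculus of Kawazumi and Morita [KM]. It isolates one component of the height of the Gross–Schoen cycle, whose total was computed by Zhang [Zh].

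## §2. The Duality Theorem.

Fix Kähler forms $\omega$ on $X$ and $\eta$ on $Y$.

**Definition 2.1.** A class $\varphi\in H^{2p}(X;\mathbf R)$ is **$\pi$-nef** if $\int_Z\varphi\ge0$ for every contracted $p$-dimensional subvariety $Z$.

Thus the $\pi$-nef classes form the polar cone of $\mathcal E_p(\pi)$.

**THEOREM 2.2.** *Equality (1.1) holds if and only if, for each $\pi$-nef class $\varphi$ and each $\epsilon>0$, there is a constant $\Lambda$ such that*
$$\int_Z(\varphi+\epsilon\,\omega^p)\ \ge\ -\Lambda\int_Z\pi^*\eta^p\tag{2.1}$$
*for all $p$-dimensional subvarieties $Z\subset X$. If there is no such $\Lambda$ for a given $\varphi$ and $\epsilon$, then $\varphi(\alpha)<0$ for some $\alpha\in\mathcal E_p(X)\cap\ker\pi_*$.*

**Proof.** The inclusion $\supset$ in (1.1) is clear. Suppose the bounds (2.1) hold, and let $\alpha\in\mathcal E_p(X)\cap\ker\pi_*$. Then $(\varphi+\epsilon\omega^p)(\alpha)\ge0$ for all $\pi$-nef $\varphi$ and all $\epsilon>0$. The Bipolar Theorem gives $\alpha\in\mathcal E_p(\pi)$.

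Suppose instead that for each integer $k\ge 1$ some $Z_k$ violates (2.1) with $\Lambda=k$. On a compact Kähler manifold the norm of an effective class is bounded by a constant times its volume. So a subsequence of $[Z_k]/\int_{Z_k}\omega^p$ converges to a class $\alpha\in\mathcal E_p(X)$. This class satisfies $\varphi(\alpha)\le-\epsilon$ and $\eta^p(\pi_*\alpha)=0$. Since $\pi_*\alpha$ is pseudoeffective, the same norm bound on $Y$ gives $\pi_*\alpha=0$. Since $\varphi$ is $\pi$-nef, $\alpha\notin\mathcal E_p(\pi)$. ∎

## §3. A Complete Family with no Special Fibre.

Let $K$ be a totally real cubic field, with ring of integers $\mathcal O$, different $\mathfrak d$ and embeddings $\sigma_1,\sigma_2,\sigma_3$. For $\tau$ in the product $\mathbf H^3$ of three upper half-planes, set
$$A_\tau=\mathbf C^3\big/\{(\sigma_j(s)+\tau_j\sigma_j(t))_j:\ s\in\mathfrak d^{-1},\ t\in\mathcal O\}.$$
The ring $\mathcal O$ acts on $A_\tau$, and $\mathrm{Tr}(st'-s't)$ is a principal polarization.

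Write $V=H_1(A_\tau;\mathbf Q)=K^2$. Then $V_{\mathbf R}=V_1\oplus V_2\oplus V_3$ is an orthogonal sum of symplectic planes. The plane $V_j$ has symplectic coordinates $(s_j,t_j)$ and complex coordinate $w_j=s_j+\tau_jt_j$.

This splitting is defined over $\overline{\mathbf Q}$, and the Galois group permutes its summands transitively. Therefore
$$\Lambda^3V_{\mathbf R}\ =\ (V_1\otimes V_2\otimes V_3)\ \oplus\ \Big(\bigoplus_{i\ne j}\Lambda^2V_i\otimes V_j\Big)$$
is a splitting into two rational Hodge structures. Call the first one $U$. We write $\langle\ ,\ \rangle$ for the symplectic forms and for their tensor products. Up to sign this pairing polarizes $U$.

**Definition 3.1.** The point $\tau$ is **special** if $dw_1\wedge dw_2\wedge dw_3$ vanishes on a non-zero rational Hodge substructure of $U$.

**Lemma 3.2.** *The special points lie in a countable union of analytic subsets of $\mathbf H^3$ of dimension $\le1$.*

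**Proof.** For $\lambda\in U_{\mathbf C}$ put $f_\lambda(\tau)=\int_\lambda dw_1\wedge dw_2\wedge dw_3$. The map $\lambda\mapsto f_\lambda$ is an isomorphism onto the polynomials of degree $\le1$ in each $\tau_j$. A rational Hodge structure of odd weight has even dimension. So a special point is a common zero of $f_\lambda$ and $f_{\lambda'}$ for two independent rational vectors $\lambda,\lambda'$. It suffices to show that these polynomials are coprime.

Let $h$ be their greatest common divisor over $\overline{\mathbf Q}$. A Galois automorphism, acting on the coefficients and permuting the variables as it permutes the $\sigma_j$, preserves $f_\lambda$ and $f_{\lambda'}$ up to sign. Hence the set of variables occurring in $h$ is Galois invariant. If it is non-empty, it contains all three variables. Then $f_\lambda$ and $f_{\lambda'}$ are both constant multiples of $h$, contrary to their independence. ∎

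**Lemma 3.3.** *Suppose $\tau$ is not special.*

*(a) If $\Phi$ is a compact Riemann surface, then $H^1(\Phi;\mathbf Q)\otimes U$ contains no non-zero Hodge class.*

*(b) The class in $H_2(A_\tau;\mathbf R)=\Lambda^2V_{\mathbf R}$ of any curve in $A_\tau$ lies in $\bigoplus_j\Lambda^2V_j$.*

*(c) $A_\tau$ is simple.*

**Proof.** Consider a morphism of rational Hodge structures from a Tate twist of $H_1(\Phi)$, or of $V$, to $U$. The holomorphic 3-form vanishes on its image for reasons of type, so the morphism is zero. This proves (a).

If $\lambda$ is the class of a curve, it follows also that the map $v\mapsto\mathrm{pr}_U(\lambda\wedge v)$ is zero. Taking $v\in V_k$ shows that $\lambda$ has no component in $V_i\otimes V_j$, where $\{i,j,k\}=\{1,2,3\}$. This proves (b).

The three remaining components of $\lambda$ are Galois conjugate, so all are non-zero and $\lambda\wedge\lambda\ne0$. Hence $A_\tau$ contains no elliptic curve. In dimension three this proves (c). ∎

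**Proposition 3.4.** *There is a smooth non-isotrivial family $g:S\to C$ of genus three curves over a smooth projective curve, with a section $\Sigma$, whose Jacobian $Y\to C$ is a family of varieties $A_\tau$, with their $\mathcal O$-action and polarization, in which no fibre is special.*

**Proof.** For a principal congruence subgroup $\Gamma\subset SL_2(K)$ of sufficiently high level, the $A_\tau$ form a polarized abelian scheme over $\Gamma\backslash\mathbf H^3$. This threefold has a projective compactification by finitely many cusps [G]. By Lemma 3.2, almost every linear section of codimension two misses the cusps and the special points. Let $C$ be such a section, smooth and connected.

The fibres over $C$ are simple, hence indecomposable. With level structures, the Torelli map in genus three is finite and surjective over the indecomposable locus (cf. [OU]). So, after a finite base change, our abelian scheme is the Jacobian of a smooth family of curves. A second base change provides a section. The family is not isotrivial because $\tau$ is not constant. ∎

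This family is fixed from now on. We regard $V$, $V_j$ and $U$ as local systems on $C$ and on every variety over $C$.

### Betti Forms

Let $B\to C$ be a morphism from a projective manifold, and let $x:B\to Y$ be a morphism over $C$. The flat coordinates $(s_j,t_j)$ of $x$ are defined modulo the lattice. Their differentials give a closed $V_{\mathbf R}$-valued 1-form
$$dx=dx_1+dx_2+dx_3,\qquad dx_j=(ds_j,dt_j),$$
whose cohomology class is rational. It is additive in $x$, and $d(kx)_j=\sigma_j(k)\,dx_j$ for $k\in\mathcal O$.

The form $\zeta_j=ds_j+\tau_jdt_j=dw_j-t_jd\tau_j$ has type $(1,0)$. Consequently
$$\theta_j(x)\ \equiv\ \tfrac12\langle dx_j,dx_j\rangle\ =\ ds_j\wedge dt_j\ =\ \frac{i\,\zeta_j\wedge\bar\zeta_j}{2\,\mathrm{Im}\,\tau_j}$$
is a closed semipositive $(1,1)$-form. Clearly
$$\theta_j(x)\wedge dx_j=0,\qquad\theta_j(x)^2=0.\tag{3.1}$$
Put $\theta(x)=\sum_j\theta_j(x)$. For $V_j$-valued 1-forms $\xi_j,\xi'_j$, reordering the factors gives
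$$-\langle\xi_1\wedge\xi_2\wedge\xi_3,\ \xi_1'\wedge\xi_2'\wedge\xi_3'\rangle=\prod_j\langle\xi_j,\xi_j'\rangle.\tag{3.2}$$

### Hodge Classes with Coefficients

We use the following theorem of Deligne [Zu, §2]. The cohomology of a projective manifold with coefficients in a polarized variation of Hodge structure carries a pure Hodge structure, compatible with pull-backs, products and duality. It satisfies the Hard Lefschetz Theorem and the Hodge–Riemann relations.

Write $\mathrm{Hdg}^k(B,\cdot)$ for the real span of the *rational* Hodge classes in degree $k$. Let $L$ be an ample class on $B$, and let $d=\dim B$. We need two consequences of the theorem.

**(H1)** The quadratic form $\int_B\langle\nu,\nu\rangle L^{d-1}$ is definite on $\mathrm{Hdg}^1(B,U)$.

**(H2)** If $d=3$, the kernel of $L$ on $\mathrm{Hdg}^3(B,U)$ has codimension $\dim\mathrm{Hdg}^1(B,U)$. On this kernel the symmetric form $q(v,v')=-\int_B\langle v,v'\rangle$ is positive definite.

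The sign in (H2) is independent of $B$ and $L$, so it can be read from one example. Take $B$ to be a fibre of $Y$, with $x$ the inclusion and $L=\theta(x)$. By (3.1) and (3.2), the class $v=dx_1\wedge dx_2\wedge dx_3$ is primitive and $q(v,v)>0$.

For any $B$ and $x$, the class $[dx]$ is a Hodge class, because the $\zeta_j$ have type $(1,0)$. The projection onto $V_j$ is a real combination of elements of $K$, so $[dx_j]\in\math{Hdg}^1(B,V)$. Hence, for any $x,y,z:B\to Y$ over $C$,
$$[dx_1\wedge dy_2\wedge dz_3]\in\mathrm{Hdg}^3(B,U).$$
In the same way, each $\langle dx_j,dy_j\rangle$ represents a real combination of divisor classes.

## §4. The Inequality on Contracted Threefolds.

Let $x,y,z$ be the three projections of $X=Y\times_CY\times_CY$, so that $\pi=x$. Define
$$u=dx_1\wedge dy_2\wedge dy_3+dz_1\wedge dx_2\wedge dz_3,\qquad\varphi=-\langle u,u\rangle.\tag{4.1}$$
By (3.2), $\varphi$ is a cubic polynomial in real divisor classes. Note that each term of $u$ has a factor pulled back by $\pi$.

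**THEOREM 4.1.** *The class $\varphi$ is $\pi$-nef.*

**Proof.** Let $Z_0\subset X$ be a contracted threefold. The function field of $\pi(Z_0)$ lies in a subfield of $\mathbf C(Z_0)$ which has transcendence degree two and is algebraically closed in $\mathbf C(Z_0)$. Choosing smooth projective models, we obtain a resolution $Z\to Z_0$ and a morphism $f:Z\to B$ onto a smooth surface, with connected fibres, through which $x$ factors. In particular, $Z\to C$ factors through $f$. We must show that $q(u,u)\ge0$ on $Z$.

Let $B^\circ\subset B$ be a dense Zariski open set over which $f$ is smooth. Let $R\subset B$ be a general hyperplane section, and set
$$D=f^{-1}(R),\qquad R^\circ=R\cap B^\circ,\qquad D^\circ=f^{-1}(R^\circ).$$
The surface $D$ is smooth and connected. Put $\mathcal N=\mathrm{Hdg}^1(Z,U)$. Each fibre $\Phi$ of $f$ over $B^\circ$ lies above a single point of $C$, so Lemma 3.3 gives
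$$\nu|_\Phi=0\ \ \text{for all }\nu\in\mathcal N,\qquad\int_\Phi dy_2\wedge dy_3=0,\qquad\int_\Phi dz_1\wedge dz_3=0.\tag{4.2}$$
We prove three facts about the subspace $[D]\cdot\mathcal N\subset\mathrm{Hdg}^3(Z,U)$.

*(i) Its dimension is $\dim\mathcal N$.* Suppose $[D]\nu=0$. Then $\int_D\langle\nu,\nu\rangle L=0$, so $\nu|_D=0$ by (H1). The map $\pi_1(R^\circ)\to\pi_1(B^\circ)$ is onto, by the Lefschetz theorem for general hyperplane sections of smooth quasi-projective varieties [GM, Part II]. Over $B^\circ$ the map $f$ is a fibre bundle with connected fibre. Hence both maps
$$\pi_1(D^\circ)\to\pi_1(f^{-1}(B^\circ))\to\pi_1(Z)$$
are onto. So $H^1(Z,U_{\mathbf R})\to H^1(D^\circ,U_{\mathbf R})$ is injective, and $\nu=0$.

*(ii) The form $q$ vanishes on it.* The class $[D]^2$ is a multiple of $[\Phi]$, and $\mathcal N$ restricts to zero on $\Phi$.

*(iii) It is orthogonal to $u$.* We must show that $\int_D\langle u,\nu\rangle=0$ for $\nu\in\mathcal N$. On $R$, the form $dx_j$ is cohomologous to a closed form $\xi_j$ vanishing near the finite set $R-R^\circ$. So $u|_D$ is cohomologous to
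$$u'=f^*\xi_1\wedge dy_2\wedge dy_3+dz_1\wedge f^*\xi_2\wedge dz_3,$$
which has compact support in $D^\circ$. By (4.2) and the Leray sequence of the bundle $D^\circ\to R^\circ$, the class $\nu|_{D^\circ}$ is represented by $f^*\nu^\circ$ for a closed $U_{\mathbf R}$-valued 1-form $\nu^\circ$ on $R^\circ$. Thus
$$\int_D\langle u,\nu\rangle=\int_{D^\circ}\langle u',f^*\nu^\circ\rangle.$$
Now integrate along the fibres. The forms $\xi_j\wedge\nu^\circ$ have top degree on $R^\circ$, and they are multiplied by the two fibre integrals in (4.2). The result is zero.

Suppose now that $q(u,u)<0$. By (i), (ii) and (iii), the space $[D]\mathcal N+\mathbf Ru$ has dimension $\dim\mathcal N+1$, and $q\le0$ on it. By (H2) it meets the kernel of $L$ in a non-zero vector, on which $q$ is positive. This is a contradiction. ∎

## §5. A Self-Linking Number.

Let $a:S\to Y$ be the Abel–Jacobi map which sends $\Sigma$ to zero. Integration along the fibres of $g$ gives a class
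$$\mu=g_*[da_1\wedge da_2\wedge da_3]\in\mathrm{Hdg}^1(C,U).$$
For a class $\gamma$ of degree one on $C$, with coefficients in a tensor product of an odd number of the $V_j$, write $Q(\gamma)=\int_C\langle\gamma,\gamma\rangle$.

The number $Q(\mu)$ is a component of the height of the null-homologous cycle $a(S_c)-(-a)(S_c)$, the algebraic analogue of a self-linking number. We use only the following formula for it. Let $\kappa$ be the relative canonical class of $S$.

**Proposition 5.1.** $Q(\mu)=\kappa^2/6>0$.

The proof rests on one identity.

**Lemma 5.2.** *Let $W$ be $\mathbf R$ or $V_i\otimes V_k$, with its symmetric pairing. If $w\in H^2(S,W)$ and $g_*w=0$, then*
$$\int_S\langle w,w\rangle=-\sum_jQ\big(g_*(w\wedge da_j)\big).$$

**Proof.** The components $ds_j,dt_j$ of $da$ restrict to a symplectic basis of $H^1$ on each fibre. By the Leray spectral sequence, $w$ is therefore represented by a form
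$$\sum_j(g^*A_j\wedge ds_j+g^*B_j\wedge dt_j)+g^*\delta.$$
Here $A_j,B_j$ are the components of a closed $W\otimes V_{\mathbf R}^*$-valued 1-form on $C$, and $\delta$ is a $W$-valued 2-form. Fibre integration gives $g_*(w\wedge da_j)=(-B_j,A_j)$. Both sides of the identity then equal $-2\sum_j\int_C\langle A_j,B_j\rangle$. ∎

**Proof of Proposition 5.1.** Write $\theta_j=\theta_j(a)$ and $\theta=\theta(a)$, and read products of two such classes as intersection numbers on $S$. We have $g_*\theta_j=1$, and $g_*(da_i\wedge da_j)=0$ for $i\ne j$. Set
$$\gamma_{ij}=g_*(\theta_i\wedge da_j)\in H^1(C,V_j),\qquad G=\sum_{i\ne j}Q(\gamma_{ij}).$$
By (3.1), $\gamma_{jj}=0$ and $\theta_j^2=0$. We apply Lemma 5.2 three times.

First take $w=\theta_2-\theta_3$. This gives
$$2\theta_2\theta_3=Q(\gamma_{21}-\gamma_{31})+Q(\gamma_{23})+Q(\gamma_{32}).\tag{5.1}$$

Next take $w=da_2\wedge da_3$, for which $\langle w,w\rangle=-4\theta_2\wedge\theta_3$. As a $V_j\otimes V_j$-valued form, $da_j\wedge da_j=\theta_j\,e_j$, where $e_j$ is a flat tensor with $\langle e_j,e_j\rangle=2$. Hence
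$$4\theta_2\theta_3=Q(\mu)+2Q(\gamma_{23})+2Q(\gamma_{32}).\tag{5.2}$$
Equations (5.1), (5.2) and their cyclic permutations show that
$$Q(\gamma_{ij}-\gamma_{kj})=\tfrac12Q(\mu)\ \ \text{ for }\{i,j,k\}=\{1,2,3\},\qquad\theta^2=G+\tfrac32Q(\mu).\tag{5.3}$$

Finally take $w=\theta-3\Sigma$. Since $da$ vanishes on $\Sigma$, the lemma and the parallelogram law give
$$\theta^2+9\Sigma^2=-\sum_jQ(\gamma_{ij}+\gamma_{kj})=-2G+\tfrac32Q(\mu),$$
where $i,k$ denote the two indices other than $j$. Comparing with (5.3), we find $\Sigma^2=-G/3$.

It remains to bring in $\kappa$. On $Y$, the form $2\theta(\mathrm{id})$ represents the Chern class of the rigidified Poincaré bundle restricted to the diagonal. Indeed, the two classes agree on the fibres, and both are multiplied by $4$ under multiplication by $2$. On each fibre of $g$, the pull-back of this bundle by $a$ is the canonical bundle twisted by $2\Sigma$ [HS, A.8.2.1]. So $2\theta-\kappa-2\Sigma$ is a multiple of the fibre class $F$. Since $\theta\Sigma=0$ and $\kappa\Sigma=-\Sigma^2$, we obtain
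$$\kappa=2\theta-2\Sigma+(\Sigma^2)F.$$
Using $\theta F=3$ and $\Sigma F=1$, we conclude that
$$\kappa^2=4\theta^2+12\Sigma^2=6Q(\mu).$$
By Arakelov's theorem [A], $\kappa^2>0$ for a non-isotrivial smooth family of genus at least two. ∎

## §6. The Examples.

Let $T=S\times_CS$. From now on $a:T\to Y$ denotes the Abel–Jacobi map of the first factor. Let $b:T\to Y$ be plus or minus that of the second factor, with a sign to be chosen. Set
$$u_a=da_1\wedge da_2\wedge da_3,\qquad u_b=db_1\wedge db_2\wedge db_3.$$
The 6-forms $\langle u_a,u_a\rangle$ and $\langle u_b,u_b\rangle$ vanish, because each is pulled back from a complex surface. Fibre integration gives $\int_T\langle u_a,u_b\rangle=\pm Q(\mu)$. Changing the sign of $b$ changes the sign of $u_b$. By Proposition 5.1 we can therefore choose the sign so that
$$-\int_T\langle u_a+u_b,\ u_a+u_b\rangle=-\kappa^2/3<0.\tag{6.1}$$

The ring $\mathcal O$ is a lattice in $\mathbf R^3$. So for each integer $m\ge1$ there are elements $k_{j,m}\in\mathcal O$ such that $\sigma_i(k_{j,m})-m\delta_{ij}$ is bounded independently of $m$.

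**Proof of Theorem 1.1.** Let $\omega_C$ be a Kähler form on $C$. Then
$$\eta=\theta(\mathrm{id})+\omega_C\qquad\text{and}\qquad\omega=\theta(x)+\theta(y)+\theta(z)+\omega_C$$
are Kähler forms on $Y$ and $X$. Consider the finite morphisms
$$\psi_m=(k_{1,m}a+k_{2,m}b,\ ma,\ mb):\ T\to X.$$
They satisfy $\psi_m^*dy=m\,da$ and $\psi_m^*dz=m\,db$. Moreover, uniformly on $T$,
$$m^{-1}\psi_m^*(dx_1,dx_2,dx_3)\longrightarrow(da_1,db_2,0).$$
By (4.1) it follows that $m^{-3}\psi_m^*u\to u_a+u_b$. Thus (6.1) gives
$$m^{-6}\int_T\psi_m^*\varphi\longrightarrow-\kappa^2/3.$$
The numbers $m^{-6}\int_T\psi_m^*\omega^3$ are bounded, while by (3.1)
$$m^{-6}\int_T\psi_m^*\pi^*\eta^3\longrightarrow\int_T\big(\theta_1(a)+\theta_2(b)\big)^3=0.$$
Hence, for small $\epsilon$, no constant $\Lambda$ makes (2.1) true for all the threefolds $\psi_m(T)$. The class $\varphi$ is $\pi$-nef by Theorem 4.1. Theorem 2.2 now provides $\alpha\in\mathcal E_3(X)$ with $\pi_*\alpha=0$ and $\varphi(\alpha)<0$. ∎

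**Proof of Theorem 1.2.** We begin with $p=4$ and $n=10$. Let $T'=T\times_CS$, and let $e:T'\to Y$ be the Abel–Jacobi map of the last factor. Set
$$\psi'_m=(k_{1,m}a+k_{2,m}b+k_{3,m}e,\ ma,\ mb):\ T'\to X,\qquad\varphi'=\varphi\wedge\theta_3(x).$$
This time the rescaled pull-back of $(dx_1,dx_2,dx_3)$ tends to $(da_1,db_2,de_3)$. The form $u$ does not involve $dx_3$, and $\theta_3(e)$ has integral one on the fibres of $T'\to T$. Therefore
$$m^{-8}\int_{T'}\psi_m'^*\varphi'\longrightarrow-\kappa^2/3.$$
Fix $m$ so large that the effective class $E=\psi'_{m*}[T']$ satisfies $\varphi'(E)<0$.

Let $[2]$ denote multiplication by two on the abelian scheme $X\to C$. It acts by the distinct scalars $2^8,2^7,2^6$ on the graded pieces of the Leray filtration of $H^8(X;\mathbf Q)$. Hence the limit
$$\beta_0=\lim_{k\to\infty}2^{-8k}[2]_*^kE$$
exists, and it is obtained from $E$ by applying a rational polynomial in $[2]_*$. So $\beta_0$ is a rational algebraic class in $\mathcal E_4(X)$.

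Since $[2]^*\varphi'=2^8\varphi'$, we have $\varphi'(\beta_0)=\varphi'(E)<0$. The map $\pi$ commutes with $[2]$, and $[2]_*$ acts on the top homology group $H_8(Y;\mathbf Q)$ by its degree $2^6$. Hence $\pi_*\beta_0=0$.

For general $p$ and $n$, let $\pi'$ be the natural map
$$X'=X\times\mathbf P^{p-4}\times\mathbf P^{n-p-6}\longrightarrow Y'=Y\times\mathbf P^{p-4}.$$
Let $\beta$ be a positive multiple of $\beta_0\times[\mathbf P^{p-4}]\times[\mathrm{pt}]$ which is the class of an integral cycle. Then $\beta$ is pseudoeffective and $\pi'_*\beta=0$. Also $(\varphi'h^{p-4})(\beta)<0$, where $h$ is the hyperplane class of $\mathbf P^{p-4}$.

It remains to check that $\varphi'h^{p-4}=\varphi\,\theta_3(x)\,h^{p-4}$ is $\pi'$-nef. Let $Z\subset X'$ be a contracted $p$-dimensional subvariety. Cut $Z$ by the pull-backs of $p-3$ general very ample divisors on $Y'$. The result is an effective 3-cycle whose image in $Y'$ has dimension at most two. Its push-forward to $X$ is a non-negative combination of threefolds contracted by $\pi$, so $\varphi$ is non-negative on it by Theorem 4.1. The classes $\theta_3$ and $h$ are nef real divisor classes on $Y'$, hence limits of rational ample classes. Passing to the limit gives $\int_Z\varphi'h^{p-4}\ge0$. ∎

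**Remark 6.1.** Theorem 4.1 does not extend to positive currents. The integrand in (6.1) is negative at some point of $T$, lying over $c\in C$, say. At that point the complex linear map $\big((da_1,db_2,0),\,da,\,db\big)$ sends the tangent space of $T$ onto a complex 3-plane tangent to the abelian variety $X_c$. The form $\varphi$ is negative on this plane, and $d\pi$ has rank at most two on it. The associated translation-invariant current on $X_c$ is closed, strongly positive and killed by $\pi_*$, yet it is negative on $\varphi$. The proof of Theorem 4.1 distinguishes chains from currents through the rationality used in (4.2).

**Question 6.2.** Equality (1.1) holds for $p=1$ by [DJV] and can fail for every $p\ge3$. Does it hold for $p=2$? Our construction depends on non-zero Hodge classes of degree $p-2=1$ with coefficients in $U$. For surfaces the corresponding classes would have degree zero, and so would already be visible in each fibre.

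## References

[A] S. Arakelov, *Families of algebraic curves with fixed degeneracies*, Math. USSR Izv. **5** (1971), 1277–1302.

[CGHX] S. Cantat, Z. Gao, P. Habegger and J. Xie, *The geometric Bogomolov conjecture*, Duke Math. J. **170** (2021), 247–277.

[DELV] O. Debarre, L. Ein, R. Lazarsfeld and C. Voisin, *Pseudoeffective and nef classes on abelian varieties*, Compositio Math. **147** (2011), 1793–1818.

[DJV] O. Debarre, Z. Jiang and C. Voisin, *Pseudo-effective classes and pushforwards*, Pure Appl. Math. Q. **9** (2013), 643–664.

[F] L. Flapan, *Monodromy of Kodaira fibrations of genus 3*, Math. Nachr. **295** (2022).

[FL₁] M. Fulger and B. Lehmann, *Morphisms and faces of pseudo-effective cones*, Proc. London Math. Soc. **112** (2016), 651–676.

[FL₂] M. Fulger and B. Lehmann, *Kernels of numerical pushforwards*, Adv. Geom. **17** (2017), 373–378.

[G] G. van der Geer, Hilbert Modular Surfaces, Springer, 1988.

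[GM] M. Goresky and R. MacPherson, Stratified Morse Theory, Springer, 1988.

[HL] F. R. Harvey and H. B. Lawson, Jr., *Boundaries of positive holomorphic chains and the relative Hodge question*, Astérisque **328** (2009), 207–221.

[HS] M. Hindry and J. Silverman, Diophantine Geometry: An Introduction, Springer, 2000.

[KM] N. Kawazumi and S. Morita, *The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes*, Math. Res. Lett. **3** (1996), 629–641.

[OU] F. Oort and K. Ueno, *Principally polarized abelian varieties of dimension two or three are Jacobian varieties*, J. Fac. Sci. Univ. Tokyo **20** (1973), 377–381.

[Zh] S.-W. Zhang, *Gross–Schoen cycles and dualising sheaves*, Invent. Math. **179** (2010), 1–73.

[Zu] S. Zucker, *Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincaré metric*, Ann. of Math. **109** (1979), 415–476.
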